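\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{propositiona}{Proposition}
\renewcommand{\thepropositiona}{\Alph{propositiona}}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\theoremstyle{remark}
\newtheorem{notation}[lem]{Notation}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathfrak{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_l}
\newcommand{\BM}{H^{\mathrm{BM}}}
\newcommand{\val}{\operatorname{val}}
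\newcommand{\df}{\operatorname{def}}
\newcommand{\cind}{\operatorname{c-Ind}}

\begin{document}
\title{Semi-infinite Deligne-Lusztig varieties of elliptic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1979, Lusztig attached an infinite-dimensional Deligne-Lusztig variety to an unramified elliptic maximal torus of a $p$-adic reductive group, and conjectured that it has homology groups realising irreducible supercuspidal representations. The known cases concern Coxeter tori, whose varieties fall apart into translates of a variety for a parahoric subgroup. For other tori this decomposition can fail.

In this paper we prove the conjecture for every unramified elliptic maximal torus, with the Borel subgroup taken in good position, over any non-archimedean local field and without restrictions on the residue field. We write the variety as a union of affine Deligne-Lusztig varieties at infinite level, which equips it with Borel-Moore homology. For a non-singular character of the torus this homology sits in one explicit degree, is supercuspidal and obeys the Deligne-Lusztig orthogonality relations; for an arbitrary character it vanishes above that degree. The geometry is controlled by the gradient flow which He-Nie and Malten used to study conjugacy classes of finite Coxeter groups.
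\end{abstract}

\tableofcontents

\section{Introduction}

In 1976, Deligne-Lusztig constructed the representations of finite reductive groups in the cohomology of varieties indexed by Weyl group elements \cite{DL}. Three years later Lusztig proposed that the same formula, read over a local field, should produce supercuspidal representations \cite{Lus79}. The resulting sets are infinite-dimensional, and an important tool for giving them a geometric structure has been Steinberg's cross section, which was generalised by Sevostyanov \cite{Sev} and He-Lusztig \cite{HL}. Building on work of He-Nie \cite{HN12}, Malten traced the Weyl group elements in these generalisations back to sequences of eigenspaces in good position \cite{Mal}. We will use the same eigenspaces to compute the homology of Lusztig's sets.

\begin{notation}
Let $K$ be a non-archimedean local field with uniformiser $\varpi$ and residue field $\mathbb{F}_q$ of characteristic $p$. Let $K_m$ be its unramified extension of degree $m$, with integers $\cO_m$, and let $\breve K$ be the completion of their union, with integers $\breve\cO$, Frobenius $F$ and valuation normalised by $\val(\varpi)=1$. Sheaves and representations have coefficients in $\Ql$ for a prime $l\neq p$.

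Let $G$ be a connected reductive group over $K$ and let $T$ be an elliptic maximal torus which splits over $\breve K$. We use the same letters for their groups of $\breve K$-points, so that $G^F=G(K)$, and regard these as perfect ind-schemes over $\overline{\mathbb{F}}_q$ \cite{Zhu,BS}. Words like smooth and finite type are meant up to perfection. We write $T_0\supset T_1\supset\cdots$ for the maximal bounded subgroup of $T$ and its congruence subgroups.

The apartment of $T$ in the reduced building over $\breve K$ contains a unique $F$-fixed point. Taking it as the origin turns the apartment into the reflection representation $V$, on which $F$ acts as an elliptic element of a twisted Weyl group. The roots $\R$ are linear forms on $V$. A Weyl chamber determines positive and negative roots $\R_\pm$, the unipotent radical $U$ of a Borel subgroup over $\breve K$, and the inversion set $\R_F:=\{\alpha\in\R_+:F\alpha\in\R_-\}$.
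\end{notation}

\begin{defn}
For a subgroup $J$ of $G$ we set
\[
X(J):=\{gJ\in G/J:\ g^{-1}F(g)\in J\,F(J)\},
\]
with the quotient taken in fpqc sheaves. The \emph{semi-infinite Deligne-Lusztig variety} is $X:=X(U)$. It carries a left action of $G^F$ and a right action of $T^F$.
\end{defn}

Lusztig expected that $X$ is an infinite-dimensional variety with homology groups $H_i(X)$, and that for each character $\theta$ of $T^F$ the component $H_i(X)_\theta$ vanishes for large $i$. For sufficiently regular $\theta$ it should be nonzero in exactly one degree, and be an irreducible supercuspidal representation there \cite{Lus79}.

For division algebras this was developed by Boyarchenko \cite{Boy} and Chan \cite{Cha20}, and for inner forms of $\mathrm{GL}_n$ by Chan-Ivanov \cite{CI21,CI23}. Ivanov derived ind-representability for minimal length elements from He-Lusztig's cross section \cite{Iva1}. For Coxeter tori, Ivanov \cite{Iva2} and Nie \cite{Nie1} showed that $X$ is a disjoint union of translates of a Deligne-Lusztig variety for a parahoric subgroup. These parahoric varieties are by now well understood for general elliptic tori under mild conditions on $p$ and $q$, through work of Lusztig, Chen-Stasinski, Chan, Nie and Ivanov-Nie \cite{Lus04,CS,Cha24,Nie2,IN}. To my knowledge the homology of $X$ itself has only been computed where it reduces to them, and in general it does not:

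\begin{example}
Let $G=\mathrm{Sp}_4$ and let $z$ be a rational hyperspecial vertex. Take a Borel subgroup of the reductive quotient at $z$ which lies in the Coxeter variety, and a generic lift $B$, so that $B$ is opposite to $F(B)$. Then $B$ comes from a point of $X$, for a torus on whose apartment $F$ acts as $-1$. If this point lay in a translate of the parahoric variety, then the apartment of $B\cap F(B)$ would contain a rational point $z'$; it does not contain $z$. Let $\xi$ be a regular direction in the chamber at infinity of $B$. The sum of the Busemann functions of $\xi$ and $F\xi$ is convex and is minimal exactly on that apartment, so $\xi$ would make an acute angle with the rational segment $[z,z']$. This is impossible, because points of the Coxeter variety are opposite to every rational Borel subgroup \cite[\S2]{Lus76}.
\end{example}

We will need only one property of the Weyl chamber.

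\begin{defn}
Set $\nabla(v):=2v-Fv-F^{-1}v$, which is the gradient of $\frac12\|v-Fv\|^2$. We call an open Weyl chamber \emph{outward} if it contains both $v$ and $\nabla(v)$ for some $v$.
\end{defn}

\begin{example}
Let $(V_k,\ldots,V_1)$ be a complete sequence of real eigenspaces of $F$. Chambers in good position with respect to it exist \cite[Lemma 5.1]{HN12}. For such a chamber there are $v_i\in V_i$ with $\alpha(v_i)>0$ whenever $\alpha$ is a positive root and $i$ is minimal with $\alpha(V_i)\neq0$ \cite[\S2]{Mal}. As $\nabla$ is a positive scalar on each $V_i$, the vector $v=\sum\varepsilon^iv_i$ for small $\varepsilon>0$ shows that the chamber is outward. In particular, every $T$ admits an outward chamber.
\end{example}

From now on we fix an outward chamber and a generic such $v$. We approximate $U$ by bounded open subgroups of $G$.

\begin{notation}
Let $u_\alpha\colon\Ga\to U_\alpha$ be a Chevalley system, with integers $C_{\alpha\beta ij}$ in its commutator formula. Let $U_{\alpha,t}$ be the subgroup of $U_\alpha$ fixing the half-space $\{\alpha+t\geq0\}$. This filtration jumps along a coset $\Gamma_\alpha$ of $\mathbb{Z}$, and $F(U_{\alpha,t})=U_{F\alpha,t}$. For a function $f\colon\R\to\mathbb{R}$ we let $\bar f(\alpha)$ be the least element of $\Gamma_\alpha$ which is $\geq f(\alpha)$. We let $J[f,m]$ be the group generated by $T_m$ and the $U_{\alpha,f(\alpha)}$, and write $J[f]:=J[f,0]$. It is always understood that $m\leq\bar f(\alpha)+\bar f(-\alpha)$ for all $\alpha$.
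\end{notation}

\begin{defn}\label{def:admissible}
We say that $f$ is \emph{subadditive} if
\begin{enumerate}[(a)]
\item $f(i\alpha+j\beta)\leq if(\alpha)+jf(\beta)+\val(C_{\alpha\beta ij})$ whenever $\alpha\neq\pm\beta$, $i,j\geq1$ and $i\alpha+j\beta$ is a root, and
\item there is a point $y$ in $V$ with $f(\alpha)\geq-\alpha(y)$ for all $\alpha$.
\end{enumerate}
It is \emph{generic} if $f(\alpha)\notin\Gamma_\alpha$ for all $\alpha$. A generic subadditive function is \emph{admissible} if
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item $f(\alpha)<f(\beta)$ whenever $\alpha$ is positive and $\beta=F^{\pm1}\alpha$ is negative, and
\item if $F^{-1}\alpha,\alpha,F\alpha$ have the same sign, then $f(F^{-1}\alpha)+f(F\alpha)-2f(\alpha)$ is nonzero of that sign.
\end{enumerate}
We write $f\preceq g$ if $g\leq f$ on $\R_+$ and $g\geq f$ on $\R_-$, and define the integer
\[
D(f):=\sum_{\alpha,F\alpha\in\R_-}\bigl|\bar f(\alpha)-\bar f(F\alpha)\bigr|+\sum_{\alpha\in\R_F}\bigl(\bar f(-\alpha)+\bar f(F\alpha)\bigr),
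\]
which only depends on the restriction of $f$ to $\R_-$.
\end{defn}

The functions $\alpha\mapsto-N\alpha(v)$ for generic $N>0$ are admissible and cofinal for $\preceq$. For them $J[f]$ is an Iwahori subgroup and $X(J[f])$ is an affine Deligne-Lusztig variety. Adding a generic positive constant on $\R_-$ preserves admissibility, and if $f\preceq g$ are admissible then so is $\max(f,g)$.

\begin{propositiona}\label{prop:A}
Let $f\geq g$ be admissible, and consider the natural map $X(J[f,m])\to X(J[g,m])$.
\begin{enumerate}[\normalfont(i)]
\item If $f$ and $g$ agree on $\R_+$, it is an iterated $\A^1$-bundle of relative dimension $\frac12\bigl(D(f)-D(g)\bigr)$.
\item If $f$ and $g$ agree on $\R_-$, it is a closed immersion.
\end{enumerate}
Moreover, $X$ is the union of the $X(U\cap J[g])$ along closed immersions, and $X(U\cap J[g])$ is the inverse limit of the $X(J[f,m])$ over all $m$ and all $f$ as in {\normalfont(i)}.
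\end{propositiona}

For inner forms of $\mathrm{GL}_n$, a description of this kind is due to Chan-Ivanov \cite{CI21}.

\begin{defn}\label{def:homology}
Given a local system $\cE$ on an ind-scheme $Z$ of ind-finite type, let $\BM_j(Z,\cE)$ be the colimit of the duals $H^j_c(Z',\cE)^*$ over closed subschemes $Z'$ of finite type. Let $\df(G)$ be the $K$-rank of the quasi-split inner form of $G$ minus that of $G$. We set
\[
H_i(X):=\operatorname*{colim}_{f,m}\ \BM_{D(f)-\df(G)-i}\bigl(X(J[f,m]),\Ql\bigr).
\]
For $f\preceq g$ and $m\leq m'$, the transition map is smooth pullback followed by closed pushforward along
\[
X(J[f,m])\longleftarrow X(J[\max(f,g),m'])\longrightarrow X(J[g,m']).
\]
This is a smooth representation of $G^F\times T^F$. For a smooth character $\theta$ of $T^F$, we let $H_i(X)_\theta$ be its largest quotient on which $T^F$ acts by $\theta$.
\end{defn}

When $T$ is anisotropic we have $H_i(X)=\bigoplus_\theta H_i(X)_\theta$. When $X$ is a disjoint union of pro-smooth pieces, this is the construction of \cite{Lus79,Boy} up to duality on each piece; the constant $\df(G)$ only normalises degrees.

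\begin{defn}
Suppose that $T$ splits over $K_m$ and consider the character $\theta\circ\mathrm{N}_{K_m/K}\circ\alpha^\vee$ of $\cO_m^\times$. Let $r_\alpha\geq0$ be the least integer such that it is trivial on $1+\varpi^{r_\alpha+1}\cO_m$, and call $\alpha$ \emph{singular} if it is trivial on all of $\cO_m^\times$. Neither depends on $m$. If there are no singular roots, then $\theta$ is \emph{non-singular}. For $x$ in $V$ we set
\[
f_x(\alpha):=r_\alpha/2-\alpha(x),\qquad J_x:=J[f_x].
\]
The hyperplanes on which some $f_x(\alpha)$ lies in $\Gamma_\alpha$ will be called \emph{walls}, and the components of their complement \emph{alcoves}. A point in an alcove is \emph{generic}, and $\ell(x,y)$ is the number of walls separating two generic points.
\end{defn}

For generic $x$, the $J_x$ are versions of the groups underlying Roche's principal series types \cite{Roc}, whilst the $F$-stable group $\cK:=J_0$ at the origin is a version of Yu's group \cite{Yu}. The character $\theta$ yields a rank one local system $\cL$ on $X(J_x)$, see \S\ref{sec:local}. We pass between $\cK$ and $X$ by sending $x$ to infinity along the ray through $v$.

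\begin{propositiona}\label{prop:B}
Let $\theta$ be a smooth character of $T^F$.
\begin{enumerate}[\normalfont(i)]
\item For any generic $x$ we have $\BM_j(X(J_x),\cL)=0$ when $j<\ell(x,Fx)$.
\item If $\theta$ is non-singular, then as $x$ moves outward along $\mathbb{R}_{>0}v$, the transition maps between the groups $\BM_{j+\ell(x,Fx)}(X(J_x),\cL)$ are isomorphisms.
\end{enumerate}
\end{propositiona}

For $x=\varepsilon v$ with $\varepsilon$ small, $X(J_x)$ is the disjoint union of the $G^F$-translates of the finite-dimensional variety $Y:=X(J_x)\cap\cK/J_x$.

\begin{propositiona}\label{prop:C}
Let $\theta$ be non-singular and let $x=\varepsilon v$.
\begin{enumerate}[\normalfont(i)]
\item The map $H^j_c(Y,\cL)\to H^j(Y,\cL)$ is an isomorphism, and both sides vanish unless $j=\ell(x,Fx)$.
\end{enumerate}
Let $\rho$ be the dual of the remaining group, and let $\cK',\rho'$ come from a second such pair $(T',\theta')$.
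\begin{enumerate}[\normalfont(i)]\setcounter{enumi}{1}
\item For every double coset $\Omega$ in $\cK\backslash G/\cK'$ meeting $G^F$, the sum
\[
\sum_{g\in\cK^F\backslash\Omega^F/\cK'^F}\dim\operatorname{Hom}_{\cK^F\cap{}^g\cK'^F}({}^g\rho',\rho)
\]
is the number of cosets $T_0^Fn\subseteq\Omega^F$ such that ${}^nT'=T$ and ${}^n\theta'=\theta$ on $T_0^F$.
\end{enumerate}
\end{propositiona}

Varieties like $Y$ appear in \cite{CS,Nie2,IN}. We treat them from scratch, so as to avoid conditions on $p$ and $q$. Together these propositions yield Lusztig's conjecture:

\begin{thm*}
Let $G$ be a connected reductive group over a non-archimedean local field, and let $X$ be the semi-infinite Deligne-Lusztig variety of an unramified elliptic maximal torus $T$ and an outward chamber. Let $\theta$ be a smooth character of $T^F$ and set
\[
i_\theta:=\sum_{\alpha\in\R_F}(r_\alpha+1)-\df(G).
\]
\begin{enumerate}[\normalfont(i)]
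\item We have $H_i(X)_\theta=0$ for $i>i_\theta$.
\end{enumerate}
Now assume that $\theta$ is non-singular.
\begin{enumerate}[\normalfont(i)]\setcounter{enumi}{1}
\item We have $H_i(X)_\theta=0$ for $i\neq i_\theta$. The representation $\pi(T,\theta):=H_{i_\theta}(X)_\theta$ is compactly induced from $T^F\cK^F$, and is a nonzero finite sum of irreducible supercuspidal representations.
\item For any other such pair $(T',\theta')$ we have
\[
\dim\operatorname{Hom}_{G^F}\bigl(\pi(T',\theta'),\pi(T,\theta)\bigr)=\bigl|T^F\backslash\{n\in G^F:{}^n(T',\theta')=(T,\theta)\}\bigr|.
\]
In particular, $\pi(T,\theta)$ does not depend on the outward chamber, and it is irreducible if and only if $\theta$ has trivial stabiliser in $N_G(T)^F/T^F$.
\item There is a sign $\epsilon$ such that the character of $\pi(T,\theta)$ equals $\epsilon\sum_{n\in N_G(T)^F/T^F}\theta(n^{-1}\gamma n)$ at every $\gamma\in T_0^F$ satisfying $\alpha(\gamma)\not\equiv1\bmod\varpi$ for all roots $\alpha$.
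\end{enumerate}
\end{thm*}

\begin{example}
Let $G^F$ be the unit group of a division algebra of degree $n$ and suppose that every $r_\alpha$ equals $r$. Then $|\R_F|=\df(G)=n-1$, so $i_\theta=(n-1)r$.
\end{example}

\begin{example}
If $F$ acts as $-1$ then every chamber is outward and $\R_F=\R_+$. For the split group of type $\mathsf{E}_8$ over $\mathbb{Q}_2$, each non-singular character of such a torus with trivial stabiliser thus yields an irreducible supercuspidal representation in degree $120+\sum_{\alpha\in\R_+}r_\alpha$.
\end{example}

\begin{rem}
Lusztig left the homology theory unspecified and allowed any Borel subgroup. The following problems are not settled here:
\begin{enumerate}[(i)]
\item Extend the Theorem to chambers which are not outward.
\item Compare $H_i(X)$ with the ordinary homology of $X$, which might differ when the $X(J[f])$ are singular or of excess dimension.
\item Determine $H_i(X)_\theta$ for singular $\theta$.
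\item Part (iv) is the kind of formula by which Chan-Oi characterise regular supercuspidal representations for large $q$ \cite{CO}. Match $\pi(T,\theta)$ with Kaletha's parametrisation \cite{Kal} whenever the latter is defined.
\end{enumerate}
\end{rem}

\section{Affine Deligne-Lusztig varieties at infinite level}

The goal of this section is Proposition \ref{prop:A}. It follows from a single lemma on enlarging a subgroup by one affine root.

\subsection{Bounded subgroups}\label{sec:groups}

We first collect what is needed from Bruhat-Tits theory, and check that it applies to the groups $J_x$ for all $p$.

An \emph{affine root} is a pair $a=(\alpha,t)$ with $t\in\Gamma_\alpha$, and we say that it \emph{lies in} a group $J$ if $U_a:=U_{\alpha,t}\subseteq J$. By the commutator formula, a subadditive function $f$ is quasi-concave in the sense of \cite[6.4.8]{BT}. Fix any system of positive roots and let $U_f^\pm$ be the product of the corresponding groups $U_{\alpha,f(\alpha)}$. According to \cite[6.4.9]{BT}, these products are groups, they are direct in any order, and
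\begin{equation}\label{eq:BT}
J[f]=U_f^+\,U_f^-\,\bigl(J[f]\cap N_G(T)\bigr).
\end{equation}
We say that $J[f]$ is \emph{of Iwahori type} if it lies in the Iwahori subgroup of a point of $V$; this holds when $f$ is generic. The same reference then gives a unique factorisation $J[f]=U_f^-T_0U_f^+$, and shows that the projection $\tau\colon J[f]\to T_0$ is a homomorphism modulo the group generated by the
\begin{equation}\label{eq:torus}
\alpha^\vee\bigl(1+\varpi^{\bar f(\alpha)+\bar f(-\alpha)}\breve\cO\bigr).
\end{equation}
All of this also holds over $K_m$ once $T$ splits. It follows that intersections of groups of Iwahori type are computed root by root, and are connected. It also follows that $J[f,m]=\tau^{-1}(T_m)$, so that $X(J[f,m])\to X(J[f])$ is a torsor under $(T_0/T_m)^F$.

\begin{lem}\label{lem:depth}
If $\gamma=i\alpha+j\beta$ is as in Definition \ref{def:admissible}, then $r_\gamma\leq\max(r_\alpha,r_\beta)+2\val(C_{\alpha\beta ij})$. Hence every $f_x$ is subadditive, and inequality {\normalfont(a)} is strict for it when $r_\alpha,r_\beta>0$. For generic $N>0$ the function $f_{Nv}$ is admissible.
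\end{lem}

\begin{proof}
Write $C:=C_{\alpha\beta ij}$. The coroot $\gamma^\vee$ lies in $\mathbb{Z}\alpha^\vee+\mathbb{Z}\beta^\vee$ unless $\alpha,\beta$ are short and $\gamma$ is long. In that case the commutator formulas in types $\mathsf{B}_2$ and $\mathsf{G}_2$ show that $|C|$ is the ratio of their squared lengths. So $C\gamma^\vee$ always lies in this lattice. We may assume that $e:=\val(C)$ is finite. Setting $r:=\max(r_\alpha,r_\beta)$, Hensel's lemma shows that every element of $1+\varpi^{r+2e+1}\cO_m$ is the $C$-th power of an element of $1+\varpi^{r+1}\cO_m$, which gives the inequality. The last claim follows from $r_{F\alpha}=r_\alpha$ and the choice of $v$.
\end{proof}

For any $y$ in $V$, the group $J_y$ lies in the parahoric subgroup of $y$. By the lemma, the roots with $r_\alpha=0$ and $f_y(\alpha)\in\Gamma_\alpha$ form a symmetric set which is closed under commutators in the reductive quotient. The image $M_y$ of $J_y$ in that quotient is therefore a connected reductive group with these roots. By (\ref{eq:BT}), the kernel $J_y^u$ is generated by $T_1$ and the $U_{\alpha,t}\subseteq J_y$ with $t>-\alpha(y)$. If $y$ lies in the closure of the alcove of $x$, then $J_x\subseteq J_y$ maps onto the Borel subgroup of $M_y$ determined by $x-y$.

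\subsection{Adding an affine root}

For later use we allow the Frobenius to be twisted.

\begin{notation}
Let $n$ be an element of $N_G(T)$ defined over some $K_m$. We set
\[
\sigma:=\mathrm{Ad}(n)\circ F,\qquad\lambda(g):=g^{-1}F(g)n^{-1},\qquad X^n(J):=\{gJ:\lambda(g)\in J\sigma(J)\},
\]
so that $\lambda(gj)=j^{-1}\lambda(g)\sigma(j)$. The map $\sigma$ permutes the affine roots and acts on $V$ as an affine isometry.
\end{notation}

\begin{lem}\label{lem:add}
Let $J\subset J'$ be of Iwahori type. Suppose that exactly one affine root $a$ lies in $J'$ but not in $J$, and that $\sigma a\neq a$. Then $X^n(J)\to X^n(J')$ is
\begin{enumerate}[\normalfont(i)]
\item a closed immersion if neither of $\sigma a,\sigma^{-1}a$ lies in $J'$,
\item an isomorphism if exactly one of them does, and
\item the restriction of the $\A^1$-bundle $G/J\to G/J'$ if both do.
\end{enumerate}
\end{lem}

\begin{proof}
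Replacing $T_0$ by $T_1$ in both groups replaces both varieties by compatible $(T_0/T_1)^\sigma$-torsors, so we may do this. Now $J$ is a connected subgroup of codimension one in a pro-unipotent group, so it is the kernel of a surjection $\phi\colon J'\to\Ga$.

A factorisation $j_1\sigma(j_2)$ of an element of $J'\sigma(J')$ is unique up to the action of $J'\cap\sigma(J')$. Hence the pair $\bigl(\phi(j_1),\phi(j_2)\bigr)$ is well defined in the cokernel $Q$ of
\[
J'\cap\sigma(J')\longrightarrow\Ga^2,\qquad d\longmapsto\bigl(\phi(d),-\phi(\sigma^{-1}d)\bigr),
\]
and it vanishes there exactly on $J\sigma(J)$. We compute the image root by root, using $\sigma a\neq a$. It is a sum of coordinate axes, containing the first one if and only if $\sigma^{-1}a$ lies in $J'$ and the second one if and only if $\sigma a$ does.

Thus the preimage of $X^n(J')$ in $G/J$ is a $\Ga$-torsor with a map to $Q$ whose zero fibre is $X^n(J)$. This map is equivariant when $c\in\Ga$ translates $Q$ by $(-c,c)$. The three cases are those in which $Q$ has dimension $2$, $1$ and $0$.
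\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
By base change we may take $m=0$. The functions $h=(1-s)f+sg$ for $0\leq s\leq1$ satisfy (a)--(d). The group $J[h]$ grows at finitely many values of $s$, where it acquires affine roots $a=(\alpha,h(\alpha))$ with all $\alpha$ of the same sign. We add these one at a time, in order of decreasing absolute height. If a commutator produces one of these new roots, then by (a) both of its arguments are new and of smaller absolute height. So the intermediate groups come from subadditive functions, and they are of Iwahori type. As $F$ fixes no root, Lemma \ref{lem:add} applies at each step.

(i): Here $\alpha$ is negative. By (c) and (d) we have $h(\beta)<h(\alpha)$ for at least one $\beta=F^{\pm1}\alpha$, and for each such $\beta$ that is positive. So we are in case (ii) or (iii) of the lemma. The value at $\alpha$ occurs twice in $D$, once for each neighbour $F^{\pm1}\alpha$. Lowering it by one changes that contribution by $-1$ if $F^{\pm1}a$ lies in the group, and by $+1$ otherwise. Hence $D$ is unchanged in case (ii) and drops by two in case (iii).

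(ii): Here $\alpha$ is positive, so $h(\beta)>h(\alpha)$ for at least one $\beta=F^{\pm1}\alpha$. We are in case (i) or (ii) of the lemma.

As $m$ and the values of $f$ on $\R_-$ tend to infinity, the groups $J[f,m]$ shrink $\varpi$-adically to $U_g:=U\cap J[g]$. The sets $J[f,m]F(J[f,m])$ therefore shrink to the closed set $U_gF(U_g)$, which gives the inverse limit. For $g\preceq g'$ the map $X(U_g)\to X(U_{g'})$ is a limit of closed immersions as in (ii), and $U$ is the union of the $U_g$.
\end{proof}

A square formed by two maps of type (i) and two of type (ii) is cartesian, since the comparison map is a closed immersion between iterated $\A^1$-bundles of the same dimension. So the transition maps of Definition \ref{def:homology} are compatible with composition.

\section{Shifts and gradient flows}

In this section we prove Proposition \ref{prop:B}. The method is a positive-depth version of the reduction of Deligne-Lusztig \cite[Theorem 1.6]{DL}, in the form in which He and He-Nie applied it to affine Weyl groups \cite{He,HN14}.

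\subsection{Local systems}\label{sec:local}

We begin by rewriting the $\theta$-part of the homology in terms of the groups $J_x$.

The Lang covering of $T_0$ and $\theta$ yield a multiplicative rank one local system $\cL$ on $T_0$. Its trace function $\theta_m$ on $T_0^{F^m}$ is $\theta^{\pm1}$ composed with the norm. Let $f$ be generic and subadditive with $f(\alpha)+f(-\alpha)\geq r_\alpha$ for all $\alpha$. By (\ref{eq:torus}), $\theta_m\circ\tau$ is a character of $J[f]^{F^m}$ for all sufficiently divisible $m$. Rank one local systems are determined by their trace functions, so $\tau^*\cL$ is multiplicative on $J[f]$. It is trivial on the root subgroups.

For two such groups $J,J'$ these local systems agree on the connected group $J\cap J'$, so their exterior product descends to $JJ'$. We keep writing $\cL$ and $\theta_m$ for all of these, and write $\cL_{x,y}$ for the local system on $J_xJ_y$. Assume from now on that $n$ preserves $\cL$. Then $\sigma(J_x)=J_{\sigma x}$, and since $\sigma^*\cL\simeq\cL$ the pullback $\lambda^*\cL$ descends to a $G^F$-equivariant local system $\cL$ on $X^n(J)$. These are compatible with pullback along the maps of Lemma \ref{lem:add}.

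Suppose that $n=1$ and that $\theta$ is trivial on $T_m^F$. Then $\cL$ is associated with the torsor $X(J[f,m])\to X(J[f])$, and we fix the sign above so that its homology is the $\theta$-isotypic part for $T_0^F$. We write $H_i(X)[\theta]$ for the corresponding part of $H_i(X)$. It is the colimit of the homology groups of $\cL$ over all admissible $f$ as above, and the $f_{Nv}$ are cofinal among these.

For $x=Nv$ we have $\bar f_x(\alpha)+\bar f_x(-\alpha)=r_\alpha+1$. Together with (c) this gives
\[
\ell(x,Fx)=\sum_{\alpha\in\R_-}\bigl|\bar f_x(\alpha)-\bar f_x(F\alpha)\bigr|=D(f_x)-\sum_{\alpha\in\R_F}(r_\alpha+1),
\]
and therefore
\begin{equation}\label{eq:colimit}
H_i(X)[\theta]=\operatorname*{colim}_{x\in\mathbb{R}_{>0}v}\ \BM_{\ell(x,Fx)+i_\theta-i}\bigl(X(J_x),\cL\bigr).
\end{equation}

\subsection{Crossing a wall}

We now compare the varieties of two adjacent alcoves.

\begin{notation}\label{not:wall}
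Let $x,x'$ lie in adjacent alcoves, and let $y$ be a point of their common face lying on only one wall $H$. Set $J:=J_x$, $J':=J_{x'}$ and $P:=J_y$. Let $a=(\alpha,t)$ be the affine root lying in $J'$ but not in $J$. With $r:=r_\alpha$, the one lying in $J$ but not in $J'$ is $b=(-\alpha,r-t)$. Using Teichm\"uller lifts and a suitable integer $k$, we parametrise $J'/(J\cap J')$ and $J/(J\cap J')$ by
\[
u_a(c):=u_\alpha(\varpi^k[c]),\qquad u_b(z):=u_{-\alpha}(\varpi^{r-k}[z]),\qquad c,z\in\A^1.
\]
If $r>0$ then $P=JJ'$. If $r=0$ then $J\backslash P$ is a projective line and $P=JJ'\sqcup J\dot s$, where $\dot s$ lifts the reflection in $H$.
\end{notation}

For any generic $x''$ on the same side of $H$ as $x$ we have
\begin{equation}\label{eq:side}
U_b\subseteq J_{x''}\cap P\subseteq J.
\end{equation}
For $r>0$ this is checked root by root. For $r=0$, the intersection fixes the segment $[y,x'']$, which begins in the alcove of $x$, and no element of $P\setminus J=J\dot sJ$ fixes a point of that alcove.

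\begin{lem}\label{lem:curve}
For $h$ in $P$, equip the curve $E_h:=\{z\in\A^1:hu_b(z)\in JJ'\}$ with the pullback of $\cL_{x,x'}$.
\begin{enumerate}[\normalfont(i)]
\item If $h\in J$, this is $\A^1$ with a constant sheaf.
\item If $h\notin J$ and $\alpha$ is singular, this is $\Gm$ with a constant sheaf.
\item Otherwise its compactly supported cohomology vanishes.
\end{enumerate}
\end{lem}

\begin{proof}
Only the coset $Jh$ matters. Let $h=u_a(c)$ and set $d:=1+\varpi^r[cz]$. Then $z$ lies in $E_h$ if and only if $d$ is a unit, and in that case a computation in $\mathrm{SL}_2$ gives
\begin{equation}\label{eq:sl2}
u_a(c)\,u_b(z)=u_{-\alpha}(\varpi^{r-k}[z]/d)\ \alpha^\vee(d)\ u_\alpha(\varpi^k[c]/d).
\end{equation}
So the sheaf is the pullback of $\cL$ along $z\mapsto\alpha^\vee(d)$. If $c\neq0$ and $r>0$, it is a nontrivial Artin-Schreier sheaf on $\A^1$. If $c\neq0$ and $r=0$, it is a Kummer sheaf on $\Gm$, which is trivial exactly when $\alpha$ is singular. For $h=\dot s$ the same holds with $d=\pm[z]$.
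\end{proof}

\begin{lem}\label{lem:shift}
Assume that $\sigma H\neq H$, so that neither of $\sigma y,\sigma^{-1}y$ lies on $H$, and consider the maps
\[
X^n(J)\longleftarrow X^n(J\cap J')\longrightarrow X^n(J').
\]
\begin{enumerate}[\normalfont(i)]
\item If $H$ separates $\sigma y$ from $\sigma^{-1}y$, then $\ell(x',\sigma x')=\ell(x,\sigma x)$ and both maps are isomorphisms.
\item If both points lie on the side of $x$, then $\ell(x',\sigma x')=\ell(x,\sigma x)+2$, the first map is an $\A^1$-bundle and the second one is a closed immersion.
\end{enumerate}
In the second case, let $X^\circ\subseteq X^n(J')$ be the open complement.
\begin{enumerate}[\normalfont(i)]\setcounter{enumi}{2}
\item If $\alpha$ is not singular, then $\BM_*(X^\circ,\cL)=0$.
\item If $\alpha$ is singular, then $n':=nF(\dot s)$ preserves $\cL$ and the corresponding twist satisfies $\ell(x,\sigma'x)=\ell(x,\sigma x)+1$. There is a map $\pi\colon X^\circ\to X^{n'}(J)$ such that $R^j\pi_!\cL$ is isomorphic to $\cL$ for $j=1,2$ and vanishes otherwise.
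\end{enumerate}
\end{lem}

\begin{proof}
The root $\sigma^{\pm1}a$ lies in $J'$ if and only if $\sigma^{\mp1}y$ is on the side of $x'$, and $\sigma^{\pm1}b$ lies in $J$ if and only if it is on the side of $x$. So (i) and (ii) follow from Lemma \ref{lem:add}. For the lengths, only the walls $H$ and $\sigma H$ can change their status.

In case (ii), (\ref{eq:side}) gives $J'\cap\sigma(J')\subseteq J$ and $J\cap\sigma(P)\subseteq\sigma(J)$. By the first inclusion, writing $\lambda(g)=j_1\sigma(j_2)$ with $j_1,j_2\in J'$ defines a map
\[
\pi\colon X^n(J')\longrightarrow Z:=\{gJ:\lambda(g)\in J\sigma(P)\},\qquad gJ'\longmapsto gj_1J.
\]
Every point of $Z$ has a representative with $\lambda(g)=\sigma(h)$ and $h\in P$. By the second inclusion $X^n(J)$ is closed in $Z$, and contains this point exactly when $h\in J$.

The fibre over this point consists of the cosets $gu_b(z)J'$ such that $u_b(z)^{-1}\sigma(hu_b(z))$ lies in $(J\cap J')\sigma(J')$. The latter set equals $J\sigma(J')$, because $U_b\subseteq\sigma(J')$. Since $U_b\subseteq\sigma^{-1}(J)\cap P\subseteq J$, the condition is equivalent to $hu_b(z)\in U_bJ'=JJ'$. So the fibre is $E_h$. Writing $hu_b(z)=uj'$ with $u\in U_b$ and $j'\in J'$, the local system on it is the pullback of $\cL$ along $j'$, which is the one in Lemma \ref{lem:curve}.

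It follows that $\pi^{-1}(X^n(J))$ is the image of $X^n(J\cap J')$. Thus $X^\circ$ is the part lying over $h\notin J$, and (iii) follows from base change.

If $\alpha$ is singular then $\dot s$ preserves $\cL$, so it maps the alcove of $x$ to that of $x'$. Hence $\ell(x,\sigma'x)=\ell(x,\sigma x')=\ell(x,\sigma x)+1$. From $\sigma(U_b)\subseteq J$ we obtain
\[
J\sigma(P\setminus J)=J\sigma(U_b\dot sJ)=J\sigma(\dot s)\sigma(J),
\]
so that $Z\setminus X^n(J)=X^{n'}(J)$. There, $R\pi_!\cL$ is pulled back along $\lambda$ from the convolution of $\cL_{x,\sigma x'}$ with $\cL_{\sigma x',\sigma x}$, which is $\cL$-equivariant under $J\times\sigma(J)$. On this double coset its cohomology sheaves have rank one in degrees $1$ and $2$ by Lemma \ref{lem:curve}(ii), and equivariance determines them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:B}(ii)]
Take $n=1$. As $F$ fixes no root, an $F$-stable wall passes through the origin. Since $v$ is generic, the open ray meets one wall at a time, and these walls are not $F$-stable. Suppose that it crosses from $x$ to $x'$ at $y$, so that $\alpha$ is positive. Then $\alpha(\nabla y)>0$, so at least one of $Fy,F^{-1}y$ lies on the side of $x$. The transition map is the one through $X(J\cap J')$, and it is an isomorphism by parts (i)--(iii) of Lemma \ref{lem:shift}.
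\end{proof}

\subsection{Gradient flows}

For singular characters we let $x$ flow towards the points of minimal displacement for $\sigma$. We first describe what is found there.

\begin{lem}\label{lem:end}
Let $x$ be generic and let $y$ lie in the closure of its alcove.
\begin{enumerate}[\normalfont(i)]
\item If $\sigma^{\pm1}y=y\pm\nu$ with $\nu\neq0$, then $X^n(J_x)$ is empty.
\item If $\sigma y=y$, then $X^n(J_x)$ is a disjoint union of copies of
\[
Y_\sigma:=\{kJ_x\in J_y/J_x:k^{-1}\sigma(k)\in J_x\sigma(J_x)\},
\]
which is smooth of dimension $\ell(x,\sigma x)$.
\item If moreover $x-y$ and $2x-\sigma x-\sigma^{-1}x$ lie in the same open Weyl chamber of $M_y$, then $Y_\sigma$ is affine.
\end{enumerate}
\end{lem}

\begin{proof}
(i): A point would have a representative with $\lambda(g)=j\in J_x$. The isometry $\varphi:=g^{-1}\circ F\circ g=j\circ\sigma$ of the building has a fixed point, and satisfies $\varphi^{-1}y=y-\nu$ and $\varphi y=j(y+\nu)$. Factorising with respect to a chamber whose closure contains $\nu$ gives $j=j_-j_+$, where $j_\pm$ fixes $y$ and $y\pm\nu$. Then $j_-^{-1}$ maps $\varphi^{-1}y,y,\varphi y$ to $y-\nu,y,y+\nu$. So the $\varphi$-orbit of $y$ runs along a geodesic line and is unbounded, which is a contradiction.

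(ii): The map $\sigma$ is a Frobenius endomorphism on the finite-dimensional quotients of the connected group $J_y$. If $X^n(J_x)$ is nonempty, Lang's theorem gives an element $g_0$ with $\lambda(g_0)=1$. It then shows that $X^n(J_x)$ is the union of the $G^F$-translates of $g_0Y_\sigma$, and these lie over a discrete subset of $G/J_y$. The Lang map is \'etale and $J_x\sigma(J_x)$ is a smooth orbit of dimension $\ell(x,\sigma x)$ relative to $J_x$, which gives the rest.

(iii): The inclusion of that orbit of a solvable group is an affine morphism, and so is the projection from $J_y/J_x$ to the flag variety of $M_y$. Hence $Y_\sigma$ is affine over the classical Deligne-Lusztig variety of $M_y$ for the chamber of $u:=x-y$. Let $w$ be the linear part of $\sigma$. By the criterion of \cite[Theorem 9.7]{DL}, that variety is affine if there is a vector $\mu$ such that $\mu-qw^{-1}\mu$ lies in this chamber and $\alpha(\mu)>0$ for all roots of $M_y$ with $\alpha(u)>0>\alpha(wu)$. The vector $\mu:=u-qwu$ has the second property, and it has the first one because
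\[
\mu-qw^{-1}\mu=(q-1)^2u+q(2u-wu-w^{-1}u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:B}(i)]
We show for all $n$ preserving $\cL$ and all generic $x$ that
\[
\BM_j(X^n(J_x),\cL)=0\qquad\text{for}\qquad j<\ell:=\ell(x,\sigma x),
\]
by induction on $\ell$. As in \cite[\S1]{HN12} and \cite[\S2.2]{Mal}, we consider the flow
\[
\dot x=\sigma x+\sigma^{-1}x-2x.
\]
Each trajectory converges to a point $y_\infty$ with $\sigma^{\pm1}y_\infty=y_\infty\pm\nu$ for some $\nu$. Affine functions restrict to finite sums of real exponentials along it, so it meets the walls finitely many times. After moving $x$ within its alcove, the trajectory avoids the intersections of two walls for dimension reasons. It never meets a $\sigma$-stable wall, because such walls are preserved by the flow.

Suppose that it crosses a wall at a point $y$. Its velocity there is $(\sigma y-y)+(\sigma^{-1}y-y)$, so at least one of $\sigma^{\pm1}y$ lies on the side that it enters. If exactly one does, then nothing changes by Lemma \ref{lem:shift}(i). If both do, then the variety that we leave is the union of an $\A^1$-bundle over one of length $\ell-2$ and an open part $X^\circ$. By induction the former has no homology below degree $(\ell-2)+2$. By induction and Lemma \ref{lem:shift}(iii) and (iv), the latter has none below degree $(\ell-1)+1$. The claim follows in this case.

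We may therefore assume that the trajectory stays in the alcove of $x$. If $\nu\neq0$ then the variety is empty by Lemma \ref{lem:end}(i). Suppose that $\nu=0$, and let $\alpha$ be a root of $M_{y_\infty}$ which is positive on $x-y_\infty$. Along the trajectory, $\alpha(x-y_\infty)$ is a positive exponential sum tending to zero, so its derivative is eventually negative. After flowing far enough Lemma \ref{lem:end}(iii) thus applies, and the claim is Artin vanishing for the smooth affine variety $Y_\sigma$.
\end{proof}

\section{Supercuspidal representations}

In this section we prove Proposition \ref{prop:C} and the main Theorem. Until the last subsection, $\theta$ is non-singular.

\subsection{The middle degree}

The variety $\cK/J_x$ need not be proper. We compensate for this with the Fourier-Deligne transform. All sheaves on $\cK$ below descend to finite-dimensional quotients.

\begin{lem}\label{lem:fourier}
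Let $\cE$ be a complex on $\A^d\times S$ and let $\mu\colon\A^d\times S\to S$ be smooth and surjective. Suppose that on $\A^d\times\A^d\times S$ we have
\[
\cE\bigl(z,\mu(c,s)\bigr)\simeq\cE(z,s)\otimes\mathcal{A}\bigl(\textstyle\sum\kappa_ic_iz_i\bigr),
\]
where $\mathcal{A}$ is a nontrivial Artin-Schreier sheaf and the $\kappa_i$ are nonzero constants. Then for the projection to $S$, the map $\mathrm{pr}_!\cE\to\mathrm{pr}_*\cE$ is an isomorphism.
\end{lem}

\begin{proof}
By smooth base change, its pullback along $\mu$ is the map from the $!$-version to the $*$-version of the Fourier transform of $\cE$. That map is an isomorphism \cite[Th\'eor\`eme 1.3.1.1]{Lau}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C}(i)]
Write $x_1:=\varepsilon v$. We first show that $\cL_{x_1,Fx_1}$ is clean, meaning that its $!$- and $*$-extensions to $\cK$ agree. We move along a minimal gallery from $x_1$ to $Fx_1$. Let $x,x'$ be consecutive in it, as in Notation \ref{not:wall}, and suppose that $\cL_{x_1,x}$ has a clean extension $\mathcal{F}$. By (\ref{eq:side}), the map
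\[
\eta\colon\cK\times\A^1\longrightarrow\cK,\qquad(k,c)\longmapsto ku_a(c)
\]
restricts to an isomorphism from $J_{x_1}J\times\A^1$ to $J_{x_1}J'$. So the two extensions of $\cL_{x_1,x'}$ are the images of $\mathcal{F}\boxtimes\Ql$ under $\eta_!$ and $\eta_*$.

If $r=0$, then $\eta$ is the open immersion of $\cK\times^JJJ'$ into $\cK\times^JP$ followed by a proper map. The sheaf is the twisted product of $\mathcal{F}$ with $\cL_{x,x'}$. As $\alpha$ is not singular, the latter has nontrivial monodromy around the smooth divisor $J\dot s$, so the two images agree. If $r>0$, we apply Lemma \ref{lem:fourier} to $\mathcal{F}(ku_a(c)^{-1})$ and the translations $k\mapsto ku_b(z)$. Its hypothesis follows from (\ref{eq:sl2}) and the equivariance of $\mathcal{F}$ under $J$.

Now set $J:=J_{x_1}$ and let $\Delta$ be the clean extension of $\cL_{x_1,Fx_1}$. As the Lang map is \'etale, $\lambda^*\Delta$ descends to a complex on $\cK/J$ which is both the $!$- and the $*$-extension of $\cL$ from $Y$. Write $\cK^u:=J_0^u$. The flag variety $\cK/J\cK^u$ is proper, so it suffices to compare the two direct images of this complex under $\cK/J\to\cK/J\cK^u$.

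Consider the positive roots $\alpha$ with $0<r_\alpha/2\in\Gamma_\alpha$. Let $h_+(c)$ and $h_-(z)$, for $c,z\in\A^d$, be the products of the Teichm\"uller parametrisations of the groups $U_{\alpha,r_\alpha/2}$ and $U_{-\alpha,r_\alpha/2}$ respectively. Then $h_+(c)$ lies in $J$, and $h_-$ parametrises $\cK^u/(J\cap\cK^u)$. After smooth base change to $\cK$, the two direct images are therefore the Lang pullbacks of $\mathrm{pr}_!\cE$ and $\mathrm{pr}_*\cE$, where
\[
\cE(z,k):=\Delta\bigl(h_-(z)^{-1}\,k\,F(h_-(z))\bigr).
\]
By the strict inequality in Lemma \ref{lem:depth}, commutators of these root groups for non-opposite roots are products of root elements in $J$. Together with (\ref{eq:sl2}), this shows that $h_-(z)^{-1}h_+(c)h_-(z)$ lies in $J$ and pulls $\cL$ back to $\mathcal{A}(\sum\kappa_\alpha c_\alpha z_\alpha)$ with all $\kappa_\alpha\neq0$. So Lemma \ref{lem:fourier} applies with $\mu(c,k)=h_+(c)k$.

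This proves that $H^*_c(Y,\cL)\simeq H^*(Y,\cL)$. By Lemma \ref{lem:end}, the variety $Y$ is smooth and affine of dimension $\ell(x_1,Fx_1)$, so only the middle degree survives.
\end{proof}

\subsection{Intertwining}

To prove the orthogonality relations we count points over large finite fields, as in Shintani descent. This leads to the Hecke algebra $\cH$ of $G(K_m)$, where $m$ is so divisible that $T$ and $T'$ split.

For generic $x$, let $e_x\in\cH$ be the idempotent of the character $\theta_m$ of $J_x^{F^m}$, and define $e'_{x'}$ likewise for $(T',\theta')$. The next lemma follows a familiar pattern from Howlett-Lehrer's work \cite{HoLe}.

\begin{lem}\label{lem:idempotents}
The elements $E_{xy}:=q^{m\ell(x,y)/2}e_xe_y$ satisfy $E_{xy}E_{yz}=E_{xz}$ for all generic $x,y,z$.
\end{lem}

\begin{proof}
In Notation \ref{not:wall}, the value of $e_xe_{x'}e_x$ at $h$ is a multiple of the sum of $\theta_m^{-1}$ over the rational points of $E_h$. So it vanishes outside of $J$ by Lemma \ref{lem:curve}(iii), and hence $e_xe_{x'}e_x=q^{-m}e_x$. For $x''$ on the side of $x$, (\ref{eq:side}) gives $e_{x''}e_xe_{x'}=e_{x''}e_{x'}$. Multiplying by $e_x$ then gives $e_{x''}e_{x'}e_x=q^{-m}e_{x''}e_x$. These two identities are the claim for adjacent $y$ and $z$. The general case follows along a minimal gallery from $y$ to $z$.
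\end{proof}

Call $n\in G(K_m)$ \emph{compatible} if ${}^nT'=T$ and ${}^n\theta'_m=\theta_m$. Then $e_xne'_{x'}=e_xe_{nx'}n$ is nonzero. Under restrictions on $p$, the following is essentially Roche's intertwining theorem \cite{Roc}. Our proof uses the geometric lemma of \cite{BZ} instead, and needs no such restrictions.

\begin{lem}\label{lem:basis}
The elements $e_xne'_{x'}$, for compatible $n$ taken modulo $T_0^{F^m}$, form a basis of $e_x\cH e'_{x'}$.
\end{lem}

\begin{proof}
In this proof all groups consist of $K_m$-points. After conjugating we may assume that $T'=T$. By the affine Bruhat decomposition the supports of these elements are disjoint, so they are linearly independent.

Let $\bar\cH$ be the space of coinvariants of $\cH$ for the left and right translations by $T_0U$, twisted by $\theta_m$ and $\theta'_m$. If $z-x$ is dominant then $J_z\cap U^-\subseteq J_x$, where $U^-$ is opposite to $U$. So $e_z$ acts on $e_x\cH$ by averaging over $J_z\cap U$, and similarly on the right. Thus an element $\varphi$ of $e_x\cH e'_{x'}$ has the same image in $\bar\cH$ as $e_z\varphi e'_{z'}$. If this image is zero then $e_z\varphi e'_{z'}=0$ for very dominant $z,z'$, and then $\varphi=0$ by Lemma \ref{lem:idempotents}. It therefore suffices to show that the images of our elements span $\bar\cH$.

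Filter $\cH$ by supports in the open unions of Bruhat cells of dimension at least a given number. The coinvariants of the graded pieces are direct sums over the orbits $T_0UnU$. Such an orbit contributes a line if $n$ is compatible, detected by integrating against $\theta_m$, and contributes nothing otherwise.

Let $n$ be compatible. By Lemma \ref{lem:idempotents}, the image of $e_xne'_{x'}$ is a nonzero multiple of that of $\varphi:=e_zne'_{z'}$. This function is a nonzero constant on $S:=(J_z\cap U^-)\,n\,(J'_{z'}\cap U^-)$, and its support consists of translates of $S$ by elements of $T_0U$ under which it is equivariant. For very dominant $z,z'$ the set $S$ lies in any prescribed neighbourhood of $n$. It then meets only the cell of $n$ and cells of larger dimension, and it meets the former inside $U\ker(\theta_m)\,nU$. So the integrand on $T_0UnU$ is constant on its support, and $\varphi$ spans the line of $n$ in the graded piece.
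\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C}(ii)]
Let $x,x'$ be the points defining $Y,Y'$. Write $J:=J_x$, $J':=J'_{x'}$, $\ell:=\ell(x,Fx)$ and $\ell':=\ell(x',Fx')$. We divide $\cK$, $\cK'$ and both sides of $\Omega$ by deep Moy-Prasad subgroups, so that everything is of finite type. Intersections of conjugates of these subgroups are connected, so this commutes with taking rational points.

Consider the quotient stack
\[
\mathcal{Z}:=\bigl[(Y\times\Omega^F\times Y')/(\cK^F\times\cK'^F)\bigr]
\]
with the local system $\cL\boxtimes\cL'^{-1}$. By part (i), Poincar\'e duality and the K\"unneth formula, its compactly supported cohomology is a single vector space $M$ in degree $\ell+\ell'$, whose dimension is the sum in the statement.

By Lang's theorem, the map $(k,\omega,k')\mapsto\bigl(k^{-1}F(k),\,k^{-1}\omega k',\,k'^{-1}F(k')\bigr)$ identifies $\mathcal{Z}$ with the quotient of
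\[
\Sigma:=\{(a,h,a')\in JF(J)\times\Omega\times J'F(J'):aF(h)=ha'\}
\]
by the connected group $J\times J'$. The set $JF(J)$ has $q^{m\ell}$ times as many $F^m$-points as $J$, and similarly for $J'$. For sufficiently divisible $m$ the trace formula therefore gives
\begin{equation}\label{eq:trace}
(-1)^{\ell+\ell'}\operatorname{tr}(F^m,M)=\frac{1}{|J^{F^m}||J'^{F^m}|}\sum_{\Sigma^{F^m}}\theta_m(a)\theta'_m(a')^{-1}=q^{m(\ell+\ell')}\operatorname{tr}(\Theta),
\end{equation}
where $\Theta$ is the operator $\varphi\mapsto(e_{Fx}e_x\,\varphi\,e'_{x'}e'_{Fx'})\circ F$ on functions on $\Omega^{F^m}$.

The image of $\Theta$ lies in $e_x\cH e'_{x'}$, so we may compute its trace on those elements of Lemma \ref{lem:basis} with $n\in\Omega$. By Lemma \ref{lem:idempotents},
\[
e_{Fx}e_x\,n\,e'_{x'}e'_{Fx'}=e_{Fx}e_xe_{nx'}e_{nFx'}\,n
\]
is a multiple of $e_{Fx}ne'_{Fx'}$. So $\Theta$ maps the line of $n$ to the line of $F^{-1}(n)$. By Lang's theorem for $T_0$, the fixed lines are those with a representative $n$ in $G^F$, and they correspond to the cosets in the statement. Let $\nu$ be their number. For such $n$, the point $z:=nx'$ satisfies $nFx'=Fz$. As $\ell(x,z)=\ell(Fx,Fz)$, the multiple is $q^{-m(\ell+\ell')/2}$.

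Hence the right-hand side of (\ref{eq:trace}) equals $\nu\,q^{m(\ell+\ell')/2}$ for all sufficiently divisible $m$. Frobenius eigenvalues are nonzero, so comparing power sums gives $\dim M=\nu$.
\end{proof}

\subsection{From finite level to infinite level}

It remains to assemble the pieces.

\begin{proof}[Proof of the Theorem]
We have $T^F=T_0^F\times\Lambda$, where $\Lambda$ consists of the values at $\varpi$ of the $F$-fixed cocharacters. As $T$ is elliptic, $\Lambda$ is central and does not depend on $T$. The space $H_i(X)_\theta$ is the largest quotient of $H_i(X)[\theta]$ on which $\Lambda$ acts by $\theta$.

(i): Combine (\ref{eq:colimit}) with Proposition \ref{prop:B}(i).

(ii), (iii): By Proposition \ref{prop:B}(ii) the colimit (\ref{eq:colimit}) equals its term at $x=\varepsilon v$, where $X(J_x)=G^F\times^{\cK^F}Y$. Proposition \ref{prop:C}(i) now shows that it vanishes for $i\neq i_\theta$, and that
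\[
\pi(T,\theta)=\cind_{\Lambda\cK^F}^{G^F}\bigl(\theta|_\Lambda\otimes\rho\bigr).
\]
If $\theta$ and $\theta'$ differ on $\Lambda$, then both sides of the formula in (iii) are zero. Otherwise Mackey's formula expresses the left-hand side as the sum of the quantities in Proposition \ref{prop:C}(ii), with $\Omega$ taken modulo the free action of $\Lambda$. This gives the formula.

In particular $\pi:=\pi(T,\theta)$ is nonzero with a finite-dimensional endomorphism algebra. So the sum $\pi^\rho$ of its isotypic components for the constituents of $\rho$ is finite-dimensional. After identifying $\Ql$ with $\mathbb{C}$ and twisting by an unramified character, $\pi$ is unitary. Any subrepresentation $\pi_1$ then splits $\pi^\rho$ into its intersections with $\pi_1$ and $\pi_1^\perp$. As $\pi^\rho$ generates $\pi$, we obtain $\pi=\pi_1\oplus\pi_1^\perp$. Hence $\pi$ is a finite sum of irreducible representations. Their matrix coefficients are compactly supported modulo the centre, so they are supercuspidal. The last two claims of (iii) now follow from the formula.

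(iv): By the Frobenius formula, the character at the regular elliptic element $\gamma$ is the sum of its traces on the finitely many translates of $Y$ modulo $\Lambda$ that it preserves. Let $\gamma_s$ be the part of $\gamma$ of finite order prime to $p$. No root is trivial on it modulo $\varpi$. Its fixed points on the affine flag variety are therefore indexed by $N_G(T)/T_0$, and so are its fixed points on $G/J_x$. Such a point $nJ_x$ lies in $X(J_x)$ if and only if $n^{-1}F(n)\in T_0$, that is, if and only if we can take $n\in N_G(T)^F$. There the left action of $\gamma$ agrees with the right action of $n^{-1}\gamma n$. The fixed point formula \cite[Theorem 3.2]{DL} now gives the claim, with $\epsilon=(-1)^{\dim Y}$.
\end{proof}

\small
\phantomsection\addcontentsline{toc}{section}{\refname}
\end{document}
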